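\documentclass{amsart}

\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathbb{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\cat}{{}^\frown}
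\newcommand{\restrict}{\upharpoonright}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}

\title{Total failure of approachability at all successor cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From a supercompact limit of supercompact cardinals we construct a model in which $\aleph_{\omega^2}$ is strong limit and approachability fails at every successor cardinal above $\aleph_1$. The failure is total: the set of points of $\mu^+$ of cofinality $\theta$ is outside the approachability ideal whenever $\theta=\mu$ is regular and uncountable, and whenever $\mu$ is singular and $\theta$ is regular with $\cf(\mu)<\theta<\mu$.
\end{abstract}

\maketitle

\section{Introduction}

K\"onig's lemma says that an infinite, finitely branching tree has an infinite branch. One cardinal higher the statement is false, and Aronszajn's counterexample is \emph{special}, that is, a union of countably many antichains. Specker \cite{specker} carried the construction to $\kappa^+$ whenever $\kappa^{<\kappa}=\kappa$, while Mitchell \cite{mitchell} showed that there need be no special $\aleph_2$-Aronszajn tree. This raises the question of whether ZFC provides such a tree on any successor cardinal above $\aleph_1$. By work of Jensen \cite{jensen}, a special $\mu^+$-Aronszajn tree amounts to a weak square sequence at $\mu$, and this implies Shelah's approachability property $\mu^+\in I[\mu^+]$. So one would like approachability to fail everywhere.

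The main obstacle is a singular strong limit cardinal $\mu$. By Specker's theorem, failure at $\mu^{++}$ requires $2^\mu>\mu^+$. Gitik and Sharon \cite{gs} showed that this is compatible with failure at $\mu^+$. Building on their forcing, Unger \cite{unger} made approachability fail at all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$ with $\aleph_{\omega^2}$ strong limit. Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{chmnsu} later obtained the tree property on the same interval. Ben-Neria, Lambie-Hanson and Unger \cite{blu} made weak square and the singular cardinals hypothesis fail together at many singular cardinals.

A second line of work asks \emph{in which cofinalities} approachability can fail. Write $S^\lambda_\theta$ for the set of ordinals below $\lambda$ of cofinality $\theta$. Shelah \cite{sh108} obtained $S^{\aleph_{\omega+1}}_{\aleph_1}\notin I[\aleph_{\omega+1}]$, and Jakob and Levine \cite{jl} replaced $\aleph_1$ by any given uncountable $\aleph_n$. Jakob \cite{jakob} obtained failure in all uncountable cofinalities at the successors of all singular cardinals of cofinality $\omega$. His model satisfies GCH, so approachability holds there at every successor of a regular cardinal. Jakob and Poveda \cite{jp} made approachability fail at the successor of every singular $\mu$, in unboundedly many cofinalities below $\mu$.

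We reach the end point of both lines in one model.

\begin{theorem}\label{main}
If it is consistent that there is a supercompact limit of supercompact cardinals, then it is consistent that $\aleph_{\omega^2}$ is strong limit and
\begin{enumerate}
\item $S^{\mu^+}_\mu\notin I[\mu^+]$ for every regular uncountable $\mu$, and
\item $S^{\mu^+}_\theta\notin I[\mu^+]$ for every singular $\mu$ and every regular $\theta$ with $\cf(\mu)<\theta<\mu$.
\end{enumerate}
\end{theorem}

In particular there is no special $\mu^+$-Aronszajn tree for any uncountable $\mu$. The ranges of cofinalities are optimal in the following sense. In ZFC we have $S^{\mu^+}_\theta\in I[\mu^+]$ if $\theta<\mu$ and $\mu$ is regular \cite{sh351}, and also if $\mu^{<\theta}=\mu$. The latter case covers $\theta=\omega$, and all $\theta\le\cf(\mu)$ when $\mu$ is singular strong limit. We make no claim about the tree property, or about weakly inaccessible cardinals, of which our model has many. Our large cardinal hypothesis is stronger than Unger's.

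The main forcing is a long version of Gitik's forcing with overlapping extenders \cite{gitik19}, written with objects in the manner of Merimovich \cite{merimovich}. Gitik \cite{gitik21} used such extenders to violate approachability together with the singular cardinals hypothesis, and Jirattikansakul \cite{jir} combined them with collapses. Our collapses are modelled on Mitchell's, with the Prikry sequences sometimes playing the part of his Cohen reals. As in \cite{unger}, we analyze them in outer models. For (2) we follow \cite{jl,jakob,jp} in adding a set that no small ground model set covers before collapsing the successor of a singular cardinal. The forcing in Claim \ref{N} is a relative of the product of one point Prikry forcings in \cite{jp}. The difficulty is that these ingredients interfere with one another, since GCH must fail everywhere and no gaps can be left between the collapses.

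Section \ref{prelim} contains the combinatorial background and the collapses. Section \ref{prep} describes the preparation. Section \ref{mainforcing} defines the main forcing and determines the cardinal structure. Section \ref{scheme} gives a scheme for producing nonapproachable points at successors of singular cardinals, and Section \ref{final} completes the proof.

\section{Preliminaries}\label{prelim}

\begin{definition}
Let $\lambda$ be regular and let $\vec a=\langle a_\beta\mid\beta<\lambda\rangle$ be a sequence of bounded subsets of $\lambda$. An ordinal $\gamma<\lambda$ is \emph{approachable} with respect to $\vec a$ if it has a cofinal subset of order type $\cf(\gamma)$ all of whose proper initial segments are among the $a_\beta$ with $\beta<\gamma$. A set $S$ is in $I[\lambda]$ if for some $\vec a$ all points of $S$ in some club are approachable.
\end{definition}

If $\nu$ is singular of cofinality $\tau$, then by \cite{sh108} there is $d:[\nu^+]^2\to\tau$ which is \emph{transitive}, meaning $d(\alpha,\gamma)\le\max(d(\alpha,\beta),d(\beta,\gamma))$ for $\alpha<\beta<\gamma$, and \emph{normal}, meaning that each \emph{fiber} $\{\alpha<\beta\mid d(\alpha,\beta)\le c\}$ has size less than $\nu$. The next lemma adapts an argument of Shelah (see \cite{eisworth}) to cardinals that need not be strong limit.

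\begin{lemma}\label{color}
Let $\tau<\theta<k<\lambda$ with $\theta,k,\lambda$ regular, and let $d:[\lambda]^2\to\tau$. Suppose that
\begin{itemize}
\item[$(*)$] for each $Y\in[\lambda]^{<k}$ there is $Y^+\in[\lambda\setminus(\sup Y+1)]^{<k}$ such that for all $\gamma>\sup Y$ and $b\in[Y]^{<\theta}$, some $\beta\in Y^+$ satisfies $d(\cdot,\beta)\restrict b=d(\cdot,\gamma)\restrict b$.
\end{itemize}
If $S^\lambda_\theta\in I[\lambda]$, then every $\gamma\in S^\lambda_\theta$ in some club has a cofinal subset on which $d$ is constant.
\end{lemma}

\begin{proof}
Given $a\subseteq\lambda$ of order type at most $\theta$ with increasing enumeration $\langle\alpha_\epsilon\rangle$, put $Y_\epsilon=\{\alpha_\epsilon\}\cup\bigcup_{\epsilon'<\epsilon}(Y_{\epsilon'}\cup Y^+_{\epsilon'})$ and $F(a)=\sup\bigcup_\epsilon Y_\epsilon^+$. Let $\gamma\in S^\lambda_\theta$ be approachable with respect to $\vec a$, as witnessed by $A$, and closed under the partial map $\beta\mapsto F(a_\beta)$. The sets $Y^+_\epsilon$ computed from $A$ lie below $\gamma$. Choose $\beta_\epsilon\in Y_\epsilon^+$ with $d(\beta_{\epsilon'},\beta_\epsilon)=d(\beta_{\epsilon'},\gamma)$ for all $\epsilon'<\epsilon$, and thin out to make $d(\beta_\epsilon,\gamma)$ constant.
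\end{proof}

Products have full support unless we say otherwise, and $\chi$-closure refers to sequences of length less than $\chi$. A poset is \emph{canonically $\chi$-closed} if every centered subset of size less than $\chi$ has a greatest lower bound. This property passes to products and term posets. We write $\le^*$ for direct extension. We use the following standard facts, often without comment.

\begin{fact}\label{standard}
Let $m$ be regular and uncountable and let $\K$ be $m$-cc.
\begin{enumerate}
\item \textup{(Easton)} If $\X$ is $m$-closed, then $\K$ is $m$-cc after forcing with $\X$, and $\X$ adds no sequences of length less than $m$ over the extension by $\K$. The product preserves stationary subsets of $m$, and each set of fewer than $m$ ordinals which it adds is covered by a ground model set of size less than $m$.
\item If $m$ is weakly compact, then products of fewer than $m$ many $m$-cc posets are $m$-cc. So is the term poset for an $m$-cc poset over a forcing of size less than $m$.
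\item Suppose that $(\X,\le^*)$ is $m$-closed, $E\subseteq\K\times\X$ is open, and every $(l,u)$ has an extension $(l',u')\in E$ with $u'\le^*u$. Then every $u$ has a direct extension $u^*$ such that $\{l\mid(l,u^*)\in E\}$ is dense.
\end{enumerate}
\end{fact}

For (2), color each pair from a large antichain by a witness to its incompatibility. For (3), build a maximal antichain in $\K$ while extending $u$.

We now describe our version of the term part of Mitchell's forcing. Let $\theta$ be regular and uncountable. Let $\langle\B_\alpha\rangle$ be an increasing chain of complete subalgebras of a complete Boolean algebra $\B$, with $|\B_\alpha|<\gamma$ whenever $\theta<\alpha<\gamma$ and $\gamma$ is inaccessible.

\begin{definition}
A condition in $\Coll_{\B}(\theta,k)$ assigns to each $(\alpha,i)\in(\theta,k)\times\theta$ pairwise disjoint values $q(\alpha,i,\beta)\in\B_\alpha$ for $\beta<\alpha$. We require that nonzero values occur for fewer than $\theta$ pairs $(\alpha,i)$, and we record only those. For $b\in\B$ we write $q'\le_bq$ if $b\wedge q(\alpha,i,\beta)\le q'(\alpha,i,\beta)$ for all $\alpha,i,\beta$. The order of the poset is $\le_1$. We call $\alpha$ a \emph{coordinate}, and $q\restrict\gamma$ is the restriction to coordinates below $\gamma$.
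\end{definition}

Think of $q(\alpha,i,\beta)$ as the truth value of ``the collapse of $\alpha$ sends $i$ to $\beta$''. The poset is canonically $\theta$-closed. By the $\Delta$-system lemma its restriction to any inaccessible $\gamma\le k$ is $\gamma$-cc. We need two operations.

\emph{Patching.} If $q'\le_bq$, there is $q''\le q$ with $q''\le_bq'$, namely
\[q''(\alpha,i,\beta)=q(\alpha,i,\beta)\vee\Big(q'(\alpha,i,\beta)-\bigvee_{\beta'}q(\alpha,i,\beta')\Big).\]

\emph{Mixing.} Suppose that we have fewer than $\theta$ conditions $q_v\le q$, all supported on coordinates at least $\gamma$, and disjoint $b_v\in\B_\gamma$. Then $q^*=q\vee\bigvee_v(b_v\wedge q_v)$, computed pointwise, satisfies $q^*\le q$ and $q^*\le_{b_v}q_v$ for all $v$.

\section{The preparation forcing}\label{prep}

We begin in a model $V^0$ where $\Lambda$ is a supercompact limit of supercompact cardinals. Let $\langle\delta_\iota\mid\iota<\Lambda\rangle$ list the supercompact cardinals below $\Lambda$ which are not limits of supercompact cardinals, and let $\delta_\iota^-=\sup_{\iota'<\iota}\delta_{\iota'}$. We call $\delta_\iota$ a \emph{marker} if $\iota$ is odd.

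Let $\bar V$ be the extension by the Easton support iteration $\mathbb L$ which performs Laver's preparation \cite{laver} for each $\delta_\iota$ on the interval $(\delta_\iota^-,\delta_\iota)$. We let the Laver function guess, along with a name for a poset, a name for a set in the resulting extension. Evaluating the second guess, Laver's proof gives the following.

\begin{fact}\label{laver}
In $\bar V$ each $\delta=\delta_\iota$ carries a function $\ell_\delta:\delta\to\bar V_\delta$ with the following property. If $T$ is generic for a $\delta$-directed closed poset, $x\in\bar V[T]$ and $\chi\ge\delta$, then in $\bar V[T]$ there is a $\chi$-supercompact embedding $j$ with critical point $\delta$ and $j(\ell_\delta)(\delta)=x$.
\end{fact}

Work in $\bar V$. Call $(\N,\le,\le^*)$ \emph{$\alpha$-admissible} if it has the Prikry property, $\le^*$ is $\alpha^+$-directed closed, and forcing with $\N$ preserves the property of having cofinality greater than $\alpha$. A \emph{stage} is an inaccessible $\alpha\in(\delta_\iota^-,\delta_\iota)$ with $\iota$ even, such that $\ell_{\delta_\iota}$ maps $\alpha$ into $\bar V_\alpha$ and $\N_\alpha=\ell_{\delta_\iota}(\alpha)$ is $\alpha$-admissible.

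We take the product version of Gitik's Easton support iteration \cite{gitikhb}. A condition in $\D$ is a function $p$ whose domain is a set of stages bounded below every inaccessible, with $p(\alpha)\in\N_\alpha$. We set $p'\le p$ if $\dom p'\supseteq\dom p$, $p'(\alpha)\le p(\alpha)$ for all $\alpha\in\dom p$, and $p'(\alpha)\le^*p(\alpha)$ for all but finitely many $\alpha\in\dom p$. If there are no exceptions, then $p'\le^*p$. Subscripts denote restrictions to intervals of stages. Note that $|\D_{<\alpha}|\le\alpha$ for a stage $\alpha$, that $|\D_{<m}|<m$ for a marker $m$, and that $(\D_{\ge\beta},\le^*)$ is $\alpha^+$-directed closed for the least stage $\alpha\ge\beta$.

\begin{lemma}\label{Dprikry}
For each interval $J$, $\D_J$ has the Prikry property. If $\chi$ is regular and $|\N_\alpha|<\chi$ for all stages $\alpha\in J$, then every name for an ordinal below $\chi$ can be bounded below $\chi$ by a direct extension.
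\end{lemma}

\begin{proof}
Let $E$ be the set of conditions which force a given statement, or the set of those which force a bound on the given name. Say that $p$ \emph{settles} $\alpha\in\dom p$ if for every $r\in\D_{J\cap\alpha}$ the following holds: if $(r,s,u)\in E$ for some $s\le p(\alpha)$ and $u\le^*p_{>\alpha}$, then $(r,p_{\ge\alpha})\in E$. This persists to direct extensions.

We can settle $\alpha$ by directly extending $p_{\ge\alpha}$. First use closure to find $u^*\le^*p_{>\alpha}$ such that for all $r,s$, if $(r,s,u)\in E$ for some $u\le^*u^*$, then $(r,s,u^*)\in E$. Then directly extend $p(\alpha)$ to decide, for each $r$, whether some $s$ in the generic for $\N_\alpha$ has $(r,s,u^*)\in E$.

Now settle all members of $\dom p$ in increasing order. Each stage $\alpha$ is changed at most $\alpha$ times, and the domain remains an Easton set. Repeating this $\omega$ times gives $p^*\le^*p$ which settles its whole domain. If $r\le p^*$ is in $E$ and $\alpha$ is the largest exceptional stage, then $(r_{<\alpha},p^*_{\ge\alpha})\in E$ has fewer exceptions. So if $p^*$ has an extension in $E$, then it has a direct extension in $E$. Both assertions follow.
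\end{proof}

Let $D$ be $\D$-generic and $V=\bar V[D]$.

\begin{lemma}\label{ground}
The following hold in $V$.
\begin{enumerate}
\item Markers are measurable. If $m$ is a marker or $\omega_1$, then every ordinal of cofinality at least $m$ in $\bar V$ has cofinality at least $m$.
\item $\Lambda$ is Mahlo. For each $A\subseteq V_\Lambda$ there are unboundedly many $\kappa<\Lambda$ with an embedding $j:V\to M$ such that $\kappa$ is the critical point, $j(\kappa)=\Lambda$, $V_\Lambda\subseteq M$, ${}^\kappa M\subseteq M$ and $j(A\cap V_\kappa)=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a stage $\alpha$, the forcing $\D_{\ge\alpha}$ adds no subsets of $\alpha$ over the extension by $\D_{<\alpha}$. So markers stay measurable, and for a regular $\chi\ge m$ only stages below $\chi$ matter. If some stage $\alpha<\chi$ has $|\N_\alpha|\ge\chi$, then it is the last such stage and $\alpha>m$. In this case we use admissibility and $|\D_{<\alpha}|\le\alpha$. Otherwise Lemma \ref{Dprikry} and closure show that $\D_{[m,\chi)}$ keeps $\cf(\chi)\ge m$, and $|\D_{<m}|<m$.

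(2) The poset $\mathbb L*\dot\D$ is a $\Lambda$-cc direct limit, and $\Lambda$ remains Mahlo. By Magidor's characterization of supercompactness \cite{magidor}, for large $\chi$ there are elementary maps $V^0_{\bar\chi}\to V^0_\chi$ with arbitrarily large critical point $\kappa<\Lambda$, sending $\kappa$ to $\Lambda$, and having this poset and a name for $A$ in their range. Such a map is the identity on the part of the poset below $\kappa$, so it lifts. Since $\kappa$ is a limit of markers, the rest of the poset adds no subsets of $V_\kappa$. Take the ultrapower of $V$ by the extender of length $\Lambda$ derived from the lifted map.
\end{proof}

By (1), a limit of markers is singular in $V$ just when it is singular in $\bar V$, and then it has the same successor in both models.

\section{The main forcing}\label{mainforcing}

We work in $V$. Fix a well-order $\lhd$ of $V_\Lambda$ which lists sets in order of rank. By recursion on $\zeta<\Lambda$ we choose $\kappa_\zeta$ and $j_\zeta$. Let $k_\zeta$ be the least marker above $\kappa_\zeta$, let $\mu_\zeta=\sup_{\eta<\zeta}\kappa_\eta$, and put
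\[(\sigma_\zeta,\theta_\zeta)=\begin{cases}(\omega,\omega_1)&\text{if }\zeta=0,\\(\mu_\zeta^+,k_{\zeta-1})&\text{if $\zeta$ is a successor},\\(\mu_\zeta^+,\mu_\zeta^+)&\text{if $\zeta$ is a limit.}\end{cases}\]
Let $\fA_\zeta$ expand $(V_\Lambda,\in,\lhd)$ by constants for the members of $V_{\theta_\zeta+1}$ and by predicates for $\bar V$, for the markers, and for the sequence which lists $j_\eta\restrict V_{\kappa_\eta+1}$ and the satisfaction relation of $\fA_\eta$ for $\eta<\zeta$. Everything that we define for the \emph{levels} $\eta<\zeta$ will be definable in $\fA_\zeta$. Choose $\kappa_\zeta>\theta_\zeta$ and $j_\zeta$ as in Lemma \ref{ground}(2) with $j_\zeta(\fA_\zeta\restrict V_{\kappa_\zeta})=\fA_\zeta$. Then $\fA_\zeta\restrict V_{\kappa_\zeta}\prec\fA_\zeta$, so $\kappa_\zeta$ is a limit of markers. Let $\Omega<\Lambda$ be the least limit ordinal with $\mu_\Omega$ regular. Thus $\mu_\Omega=\Omega$.

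Fix $\zeta$ and write $\kappa,j$ for $\kappa_\zeta,j_\zeta$. For $z\in V_\Lambda\setminus V_\kappa$ let
\[\Lambda_\zeta(z)=\sup\{j(h)(z)\mid h:V_\kappa\to\kappa\}<\Lambda.\]
By diagonalization this has cofinality greater than $\kappa$. The set $V_{\Lambda_\zeta(z)}$ contains $z$ and is closed under $j(h)$ for all $h:V_\kappa\to V_\kappa$. In particular it is elementary in $\fA_\zeta$.

An \emph{object} of level $\zeta$ is a partial elementary map $x$ from $\fA_\zeta$ to itself with $|x|<\kappa$ and range in $V_\kappa$. Let $\hat x$ be its elementary extension to the Skolem hull of $\dom x$. It fixes $V_{\theta_\zeta+1}$ pointwise and has range in $V_\kappa$. For $y\subseteq V_{\Lambda_\zeta(z)}$ of size at most $\kappa$, let $\mc_y=(j\restrict y)^{-1}$. This is an object for $j(\fA_\zeta)$, so we obtain a $\kappa$-complete ultrafilter $\cE_\zeta(y)$ on the objects with domain contained in $y$ by
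\[A\in\cE_\zeta(y)\iff\mc_y\in j(A).\]
There are at most $\kappa$ such objects. For a function $h$ on them, write $[h]=j(h)(\mc_y)$. If $a$ is in the hull of $y$, then $[x\mapsto\hat x(a)]=a$. Since $\mc_y$ is the value at an enumeration of $y$ of a function in the range of $j$, we also have:
\begin{itemize}
\item[$(\dagger)$] If $h$ takes values in $V_\kappa$, then $[h]\in V_{\Lambda_\zeta(z)}$. If moreover $y\cup\{[h]\}\subseteq y'$, then $x([h])=h(x\restrict y)$ for $\cE_\zeta(y')$-almost all $x$.
\end{itemize}

Next we specify the cardinals to be preserved. A \emph{parameter for $\zeta$} is a set $z\in\bar V$ of markers of order type $\omega+1$ with $\max z>\theta_\zeta$, such that for each $n$ its elements of index $2n$ and $2n+1$ are consecutive markers. Let $Z_\zeta(z)$ be $z$ if $\zeta\le\omega$, and the set of all markers up to and including $\max z$ if $\zeta>\omega$. Let $R_\zeta(z)$ consist of $\theta_\zeta$ and those of the following cardinals which lie above $\theta_\zeta$: the members of $Z_\zeta(z)$, its regular limit points, and the successors of its singular limit points. For $\theta\in R_\zeta(z)$ let $\theta^\dagger$ be the least member of $Z_\zeta(z)\cup\{\Lambda\}$ above $\theta$. Put
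\[\Q_\zeta(z)=\prod_{\theta\in R_\zeta(z)}\Coll_\B(\theta,\theta^\dagger),\qquad\G_\zeta(z)=\Coll_\B(\kappa_\zeta,k_\zeta),\qquad\C_\zeta=\Add(\sigma_\zeta,k_\zeta).\]
The algebras $\B$ and $\B_\alpha$ depend on $\zeta$ and $z$ and are specified after the next definition.

\begin{definition}
Let $z$ be a parameter for $\xi$. A \emph{precondition} for $\R_\xi(z)$ is a sequence $p=\langle p_\zeta\mid\zeta<\xi\rangle$ in which finitely many levels are designated as \emph{used}. Each used level $\zeta$ carries a parameter $w_\zeta\in V_{\kappa_\zeta}$ for $\zeta$. Let $z_\zeta$ be $w_{\zeta'}$ for the least used $\zeta'>\zeta$, or $z$ if there is none.
\begin{enumerate}
\item Every level carries a function $f_\zeta:y_\zeta\to V_{\kappa_\zeta}$, where $y_\zeta\subseteq V_{\Lambda_\zeta(z_\zeta)}$ and $|y_\zeta|\le\kappa_\zeta$. We write $\F_\zeta$ for the poset of such functions.
\item A used level also carries $q_\zeta\in\Q_\zeta(w_\zeta)\restrict\kappa_\zeta$, $g_\zeta\in\G_\zeta(w_\zeta)$ and $c_\zeta\in\C_\zeta$.
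\item An unused level also carries a set $A_\zeta\in\cE_\zeta(y_\zeta)$ of objects defined at $z_\zeta$, a condition $q_\zeta\in\Q_\zeta(z_\zeta)\restrict\Lambda_\zeta(z_\zeta)$, an ordinal $\beta_\zeta<\Lambda_\zeta(z_\zeta)$, and functions $g_\zeta,c_\zeta$ on $A_\zeta$. Here $c_\zeta(x)\in\C_\zeta$, and $g_\zeta(x)\in\G_\zeta(x(z_\zeta))$ depends only on $x(z_\zeta)$.
\end{enumerate}
It is a \emph{condition} if for all unused $\zeta$ and $x\in A_\zeta$ we have $p\restrict\zeta,\ q_\zeta\restrict\beta_\zeta\in\dom\hat x$, and $y_\eta\subseteq\dom x$ whenever $\eta<\zeta$ and no level in $(\eta,\zeta)$ is used.

We set $p'\le^*p$ if they have the same used levels and parameters, and at each level $f'\supseteq f$, $q'\le q$ and
\begin{itemize}
\item if the level is used, then $g'\le g$ and $c'\le c$;
\item if it is unused, then $\beta'\ge\beta$, and all $x\in A'$ satisfy $x\restrict y\in A$, $g'(x)\le g(x\restrict y)$ and $c'(x)\le c(x\restrict y)$.
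\end{itemize}
For a condition $p$, an unused $\zeta$ and $x\in A_\zeta$, the \emph{one step extension} $p\cat x$ is $\hat x(p\restrict\zeta)$ below $\zeta$ and agrees with $p$ above $\zeta$. Its level $\zeta$ is used and carries
\[x(z_\zeta),\quad f_\zeta\oplus x,\quad\hat x(q_\zeta\restrict\beta_\zeta),\quad g_\zeta(x),\quad c_\zeta(x),\]
where $f\oplus x$ is $f$ overwritten by $x$. We set $p'\le p$ if $p'\le^*r$ for some $r$ obtained from $p$ by finitely many one step extensions.
\end{definition}

Let $\pi(p)$ be the result of making all $q,\beta,g,c$ in $p$ trivial, and let $\P_\xi(z)$ be the suborder of conditions with $\pi(p)=p$. It does not depend on the algebras, and by the $\Delta$-system lemma it is $(2^{\mu_\xi})^+$-cc. If $\zeta<\zeta_1<\dots<\zeta_n$ are the used levels of $p$ from $\zeta$ on, put
\[t_\alpha^p(\zeta)=f_\zeta(f_{\zeta_1}(\cdots f_{\zeta_n}(\alpha)\cdots))\]
when this is defined. Extensions preserve this value. Indeed, if $x$ is inserted as the next used level above $\eta$, then $y_\eta\subseteq\dom x$, and $\hat x(f_\eta)(x(a))=f_\eta(a)$ for $a\in y_\eta$. So we have names $\dot t_\alpha$ for partial functions on $\xi$. These are the Prikry sequences.

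The algebra $\B$ for $\zeta$ and $z$ is the completion of $\P_\zeta(z)\times\Add(\sigma_\zeta,\Lambda)$, with each element coded by the $\lhd$-least antichain that represents it. The complete subalgebra $\B_\alpha$ is generated by the truth values of ``$\dot t_\beta(\eta)=v$'' for $\beta\le\alpha$, $\eta<\zeta$ and $v<\kappa_\eta$, together with the bits of the Cohen functions of index at most $\alpha$. The chain condition gives the required bound on $|\B_\alpha|$.

By induction $\R_\zeta(z)\in V_\Lambda$, and it is definable from $z$ in $\fA_\zeta$. So it belongs to $V_{\Lambda_\zeta(z)}$ when $z\notin V_{\kappa_\zeta}$, and to $V_{\kappa_\zeta}$ when $z\in V_{\kappa_\zeta}$. Going up through the levels, enlarging $y_\zeta$ and shrinking $A_\zeta$, we can therefore directly extend any precondition to a condition. This leaves alone any initial segment which is already a condition, and we will do it tacitly. We count a precondition as a member of an open set if all conditions directly extending it are members.

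The final model comes from a second order on the same conditions. Define $p'\preceq^*p$ like $p'\le^*p$, except that we only require $q'_\zeta\le_bq_\zeta$ and, at used levels, $g'_\zeta\le_bg_\zeta$. Here $b=(\pi(p'\restrict\zeta),c'_\zeta)$ at used levels and $b=(\pi(p'\restrict\zeta),\emptyset)$ at unused ones. Define $\preceq$ from $\preceq^*$ as we defined $\le$ from $\le^*$. Finally, write $p'\le_\zeta p$ if $p'\le^*p$ and they agree at all levels up to and including $\zeta$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Both $\le$ and $\preceq$ are transitive, and a finite sequence of one step extensions can be rearranged to use its levels in any order. In particular $\{p\cat x\mid x\in A_\zeta\}$ is predense below $p$.
\item The identity is a projection from the order $\le$ to the order $\preceq$.
\item The order $\le_\zeta$ is $\kappa_\zeta^+$-closed.
\end{enumerate}
\end{lemma}

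\begin{proof}
Let $\eta<\zeta$ be unused and $x\in A_\zeta$. As $|A_\eta|\le\theta_\zeta$, we have $A_\eta\subseteq\dom\hat x$ and $\hat x(A_\eta)=\hat x[A_\eta]$. By elementarity, one step extensions are conditions, and
\[(p\cat x')\cat x=(p\cat x)\cat\hat x(x')\quad\text{for }x'\in A_\eta.\]
Elementarity also shows that if $p'\le^*p$ and $x\in A'_\zeta$, then $p'\cat x\le^*p\cat(x\restrict y_\zeta)$, and similarly for $\preceq^*$. This gives (1). For (2), if $p'\preceq^*r$, patch each collapse of $p'$ over the corresponding one of $r$. This gives $p''\le^*r$ with $p''\preceq^*p'$. For (3), each component of a level $\zeta'$ is $\sigma_{\zeta'}$-closed.
\end{proof}

By Lemma \ref{ground}(1), $\mu_\omega$ has cofinality $\omega$ in $\bar V$. Fix a parameter $z^*$ for $\Omega$ whose first $\omega$ elements are cofinal in $\mu_\omega$. Let $\R$ be $\R_\Omega(z^*)$ below a condition with no used levels. Let $G$ be generic for $(\R,\preceq)$ and put $W=V[G]$. Every level is used by some condition in $G$, and $w_\zeta$ does not change once $\zeta$ is used.

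From now on we argue with $\le$. By Lemma \ref{basic}(2) a condition forces the same statements about $W$ in both orders. Hence
\begin{itemize}
\item[$(\ddagger)$] if $p'\preceq p$, then $p'$ forces every statement about $W$ that $p$ forces.
\end{itemize}

Below a condition using $\zeta$, the forcing has the $\kappa_\zeta$-cc factor
\[\K_\zeta=\R_\zeta(w_\zeta)\times(\Q_\zeta(w_\zeta)\restrict\kappa_\zeta)\times\C_\zeta.\]
Direct extension on the complementary factor is $\kappa_\zeta$-closed.

We turn to the Prikry lemma. We prove it for $\R_\xi(z)\times\X$, where $\X$ is $\mu_\xi^+$-closed and all extensions in $\X$ count as direct. Write a one step extension at $\zeta$ as $p\cat x=(l,c,q,g,f,u)$. Here $l$ is the part below $\zeta$, and $u$ is the part above $\zeta$ together with the coordinate in $\X$. We call $(q,g,f,u)$ the \emph{top} of $p\cat x$. Tops are ordered by $\le^*$, with $u$ allowed to come from a precondition.

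\begin{lemma}\label{tops}
Let $\zeta$ be unused in $p$. For each $x\in A_\zeta$ let $\cD_x$ be a dense open set of tops below the top of $p\cat x$. Then there is $p^*\le^*p$ with $p^*\restrict\zeta=p\restrict\zeta$ such that for all $x\in A_\zeta^*$ we have $c^*_\zeta(x)=c_\zeta(x\restrict y_\zeta)$ and the top of $p^*\cat x$ is in $\cD_{x\restrict y_\zeta}$.
\end{lemma}

\begin{proof}
We drop the subscript $\zeta$, so that $z$ now stands for $z_\zeta$. By Fact \ref{standard}(3), the set $\cD'_x$ of $(g,f,u)$ for which $\{q\mid(q,g,f,u)\in\cD_x\}$ is dense is a dense open set.

We build a decreasing sequence $\langle(f^\alpha,u^\alpha)\mid\alpha<\kappa\rangle$, starting from $p$. Once $f^\alpha$ is defined, we enumerate its domain as $\{a_{\alpha,i}\mid i<\kappa\}$ and fix $h_\alpha:V_\kappa\to\kappa$ with $\dom f^\alpha\subseteq V_{j(h_\alpha)(z)}$. At step $\alpha$ we consider the objects $x$ such that $x\restrict y\in A$, $x(z)$ has rank $\alpha$, and
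\[\dom x\subseteq\{a_{\beta,i}\mid\beta,i<\alpha\},\qquad\ran x\subseteq\bigcup_{\beta<\alpha}V_{h_\beta(x(z))}.\]
There are fewer than $\kappa$ of them. For each in turn, we extend the current $f$, the current $u$ and the value $g_{x(z)}$ that $g$ assigns to $x(z)$ so that $(g_{x(z)},f\oplus x,u)\in\cD'_{x\restrict y}$. Each value of $g$ is changed at only one step, and $(f,u)$ ranges over a $\kappa^+$-closed poset. So at the end we have $g^*$, $f^*$ and $u^*$. Let $y^*=\dom f^*$. Since $z$ has rank at least $\kappa$, the object $\mc_{y^*}$ satisfies the image under $j$ of the requirements above. Hence almost every object on $y^*$ was considered.

For each such $x$ choose a maximal antichain $\mathcal A_x\in V_\kappa$ below $\hat x(q\restrict\beta)$ consisting of conditions $a$ with $(a,g^*(x),f^*\oplus x,u^*)\in\cD_{x\restrict y}$. Then $[x\mapsto\mathcal A_x]$ is a maximal antichain below $q\restrict\beta$ in $\Q_\zeta(z)$, and by $(\dagger)$ it belongs to $V_{\Lambda_\zeta(z)}$. Choose a member $a$ compatible with $q$, let $q^*=q\wedge a$, and let $\beta^*\ge\beta$ bound the coordinates of $a$. Add $a$ to $y^*$ and shrink the measure one set so that $x(a)\in\mathcal A_{x\restrict y^*}$ always holds.
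\end{proof}

\begin{lemma}\label{prikry}
Let $\chi$ be regular and greater than $\kappa_\zeta$ for all $\zeta<\xi$. Every condition in $\R_\xi(z)\times\X$ has a direct extension which decides a given statement, and one which forces a given name for an ordinal into a set of size less than $\chi$. If $\xi$ is a limit, the latter can be taken to be a $\le_\zeta$-extension for any given $\zeta<\xi$.
\end{lemma}

\begin{proof}
Let $E$ be the dense open set of conditions with the desired property, and call a condition \emph{good} if it has a direct extension in $E$. Note that $r$ is good if $r\cat x\in E$ for all $x\in A_\zeta$. Let $p$ be given. A \emph{$\zeta$-extension} of $p$ is the result of finitely many one step extensions (possibly none) at levels below $\zeta$. There are fewer than $\sigma_\zeta$ of these.

We go up through the unused levels $\zeta$, applying Lemma \ref{tops} to the current condition. We let $\cD_x$ consist of the tops $T$ such that for every $\zeta$-extension $r$, either $T$ has the following property or no extension of $T$ has it: $(l,c,T)\in E$ for some direct extension $(l,c)$ of the corresponding part of $r\cat x$. This set is dense by closure. Level $\zeta$ is changed only at steps up to $\zeta$, so the construction survives limit steps and yields $p^*\le^*p$.

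We claim that if $r$ is a $\zeta$-extension of $p^*$ and $r\cat x$ is good for almost all $x\in A^*_\zeta$, then $r$ is good. By construction there are witnesses $(l_x,c_x,T_x)\in E$ in which $T_x$ is the top of $p^*\cat x$. Let $l=[x\mapsto l_x]$. Then $l\le^*r\restrict\zeta$ by \L o\'s's theorem. Replace $r\restrict\zeta$ by $l$, add $l$ to $y_\zeta$, and use $x\mapsto c_x$ as the new $c_\zeta$. By $(\dagger)$ we can shrink $A_\zeta$ so that all one step extensions at $\zeta$ lie in $E$. This proves the claim.

Suppose that $p$ is not good. Then neither is $p^*$. Shrink each $A^*_\zeta$ so that $r\cat x$ is not good for any remaining $x$ and any $\zeta$-extension $r$ of $p^*$ which is not good. Take an extension of the resulting condition which lies in $E$. It is a direct extension of some $p^*\cat x_1\cat\cdots\cat x_n$, where the $x_i$ come from the smaller sets and have increasing levels. By induction this condition is not good, a contradiction.

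For the last assertion, take an unused $\zeta'>\zeta$. For $x\in A_{\zeta'}$ let $\cD_x$ be the set of tops $T$ with $(l,c,T)\in E$, where $(l,c)$ comes from $p\cat x$. It is dense by what we have proved and Fact \ref{standard}(3), applied to $\K_{\zeta'}$. Apply Lemma \ref{tops} and take the union of the resulting $\kappa_{\zeta'}$ small sets.
\end{proof}

Another application of Fact \ref{standard}(3) gives the following.

\begin{corollary}\label{bounded}
If $p\in\R$ uses $\zeta$ and $\dot a$ names a bounded subset of $\kappa_\zeta$, then some $p^*\le^*p$ with the same part in $\K_\zeta$ forces that $\dot a$ is equal to a given $\K_\zeta$-name.
\end{corollary}

We now analyze the interval $[\theta_\xi,k_\xi]$ for a fixed $\xi<\Omega$. By the corollary it is enough to study $\K_{\xi+1}$. Work below a condition which uses $\xi$ and $\xi+1$. If $\xi>0$, assume that it uses a level below $\xi$, and that the last such level $\eta$ is $\xi-1$ if $\xi$ is a successor and at least $\omega$ if $\xi>\omega$. Put $w=w_\xi$ and $Z=Z_\xi(w)$. If $\xi$ is a limit, then $\mu_\xi$ is a singular limit point of $Z$, and $Z_\zeta(w)=Z$ for all $\zeta\in(\eta,\xi)$.

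For such $\zeta$, let $\C_\zeta^*$ and $\G_\zeta^*$ be the posets of all classes $[c_\zeta]$ and $[g_\zeta]$. The first is $\Add(\sigma_\zeta,X)$ for some set $X$. The second is an ultraproduct of $\kappa_\zeta$ posets of the form $\G_\zeta(w')$ by a $\kappa_\zeta$-complete ultrafilter, so it is canonically $\kappa_\zeta$-closed and $k_\zeta$-cc. Let $\U$ be the product of the following \emph{factors}:
\begin{enumerate}
\item[(i)] $\K_\eta\times\G_\eta(w_\eta)$ if $\xi>0$, and $\F_\eta$ if $\xi$ is a successor;
\item[(ii)] $\G_\xi(w)$, $\F_\xi$ and, for $\zeta\in\{\xi,\xi+1\}$, the poset $\C_\zeta$ and the individual collapses in $\Q_\zeta(w_\zeta)\restrict\kappa_\zeta$;
\item[(iii)] if $\xi$ is a limit, for each $\zeta\in(\eta,\xi)$, the posets $\F_\zeta$, $\C^*_\zeta$, $\G_\zeta^*$ and the individual collapses in $\Q_\zeta(w)\restrict\Lambda_\zeta(w)$.
\end{enumerate}
The \emph{floor} of a factor is $\theta$ for $\Coll_\B(\theta,\cdot)$, $\kappa_\zeta$ for $\G_\zeta^*$, $\sigma_\zeta$ for $\C_\zeta$ and $\C_\zeta^*$, and $\kappa_\zeta^+$ for $\F_\zeta$. Each of these is canonically closed up to its floor. We give the $k_\eta$-cc factor $\K_\eta\times\G_\eta(w_\eta)$ floor $0$. We write $\U_{<m}$ and $\U_{\ge m}$ for the products of the factors with floor below $m$ and at least $m$.

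The \emph{splitting points} are $\kappa_\xi$, $k_\xi$, the members of $Z$ above $k_\eta$ (all members if $\xi=0$), and $\theta_\xi$ if $\xi$ is not a limit. If $m$ is a splitting point, then fewer than $m$ factors have floor below $m$, and each of these is $m$-cc. Also $m$ is measurable, except when $m=\omega_1$ and $\U_{<m}=\C_0$. So $\U_{<m}$ is $m$-cc and $\U_{\ge m}$ is $m$-closed.

\begin{lemma}\label{outer}
Below our condition, $\K_{\xi+1}$ is absorbed by $\U*\dot\Sb$, where $\dot\Sb$ is trivial unless $\xi$ is a limit. In that case it depends only on the factors in \textup{(iii)} and is forced by $\U$ to be $\mu_\xi^+$-cc.
\end{lemma}

\begin{proof}
The factors in (i) and (ii) are factors of $\K_{\xi+1}$, and they exhaust it unless $\xi$ is a limit. In that case the remaining factor $\Sb^0$ consists of $f_\eta$ and the levels in $(\eta,\xi)$. If $r\in\Sb^0$ has last used level $\zeta$, let $[r]$ be the sequence of the tuples $(f,[c],[g],q)$ at the levels in $(\zeta,\xi)$. Let $H$ be generic for the factors in (iii), and let $\Sb$ consist of those $r$ with $[r]$ in the corresponding part of $H$.

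If a condition $h$ for the factors in (iii) lies below $[r]$ on these levels, then by \L o\'s's theorem there is $r'\le_\zeta r$ with $[r']\le h$ there. Any extension $r''$ of $r'$ satisfies $[r'']\le h$ on its own levels, so we can extend $h$ to force $r''\in\Sb$. Thus every dense subset of $\Sb^0$ from the extension by (i) and (ii) has dense intersection with $\Sb$. This gives the absorption.

The same argument shows that two members of $\Sb$ are compatible in $\Sb$ if they have the same last used level $\zeta$, compatible functions $f_\zeta$, and otherwise agree up to level $\zeta$. There are only $\mu_\xi$ possibilities for $\zeta$ and this common part. By Easton's lemma at a splitting point between $\kappa_\zeta$ and $\mu_\xi$, the poset $\F_\zeta$ remains $\mu_\xi^+$-cc after forcing with $\U$. The chain condition follows.
\end{proof}

So when we study subsets of $k_\xi$ in $W$, we may assume that they lie in an extension by $\U*\dot\Sb$. We call this the \emph{outer model for $\xi$}.

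\begin{corollary}\label{cardinals}
The following hold in $W$.
\begin{enumerate}
\item The regular cardinals in $[\theta_\xi,k_\xi]$ are $\kappa_\xi$, $k_\xi$ and the members of $R_\xi(w_\xi)$.
\item If $\theta\le\chi<\Omega$, $\theta$ is regular and $\chi$ is regular in $\bar V$, then $\cf(\chi)\ge\theta$.
\item $\Omega$ is inaccessible, $\mu_\xi$ is strong limit for each limit $\xi<\Omega$, and $\mu_\omega=\aleph_{\omega^2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each cardinal $\theta$ listed in (1) is a splitting point, a regular limit of splitting points, or the successor of a singular limit of splitting points. So by Easton's lemma, $\U$ preserves having cofinality at least $\theta$. So does $\Sb$, which is $\theta$-cc. Now let $\alpha$ be a coordinate of the collapse at level $\xi$ with floor $\theta$. Map $i<\theta$ to $\beta$ if some $p\in G$ using $\xi$ has $(\pi(p\restrict\xi),c_\xi)$ below the value of this collapse at $(\alpha,i,\beta)$. This is a partial function by the definition of $\preceq$, and it is onto $\alpha$ by density. This proves (1), and (2) follows with Lemma \ref{ground}(1).

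By Corollary \ref{bounded}, each $\mu_\xi$ with $\xi\le\Omega$ a limit is strong limit. Given $\kappa_\zeta$ many names for ordinals below $\Omega$, we can bound them all by Lemma \ref{prikry} and the closure of $\le_\zeta$. So $\Omega$ is regular. Finally, for $n<\omega$ the set $w_n\setminus\theta_n$ has order type $\omega+1$ by elementarity. So the cardinals in $[\theta_n,k_n]$ have order type between $\omega$ and $\omega\cdot2$, and $\mu_\omega=\aleph_{\omega^2}$.
\end{proof}

\section{A scheme for the failure of approachability at successors of singulars}\label{scheme}

In this section we isolate the effect of $\D$. The main forcing plays no part here.

\begin{definition}
Let $N$ be an inner model and let $\tau<\nu<\lambda$. Consider the game of length $\tau$ in which, at round $i$, player I plays $h_i:\lambda\to\lambda$ and player II plays $\alpha_i<\lambda$. Player II wins if no $X\in N$ with $|X|^N<\nu$ meets all the intervals $[\alpha_i,h_i(\alpha_i))$. We say that $\lambda$ is \emph{$(\tau,\nu)$-wild over $N$} if I has no winning strategy.
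\end{definition}

Wildness is preserved by forcing which adds no subsets of $2^\lambda$. It is also preserved by forcing of size less than $\cf(\lambda)$. To see this, given a name for a strategy, let I play in the ground model the pointwise supremum of all its possible moves.

\begin{lemma}\label{uncovered}
Let $\lambda$ be $(\tau,\nu)$-wild over $N$. Let $C$ be generic for a $\tau^+$-closed poset. Suppose that in $V[C]$, $\theta$ is regular with $\tau<\theta\le\cf(\lambda)$. Then in any $\theta$-cc extension of $V[C]$, every cofinal $B\subseteq\lambda$ has a proper initial segment which is not covered by a set $X\in N$ with $|X|^N<\nu$.
\end{lemma}

\begin{proof}
By the chain condition there is $h:\lambda\to\lambda$ in $V[C]$ such that $B$ meets every interval $[\alpha,h(\alpha))$. Given a name $\dot h$ and a condition, let I play as follows in $V$, maintaining a decreasing sequence of conditions. At round $i$ he chooses, for each $\alpha$, an extension of the current condition deciding $\dot h(\alpha)$. He plays the function $h_i$ of decided values, and then passes to the extension chosen for $\alpha_i$. Some play by II defeats this strategy, and a lower bound forces $\dot h(\alpha_i)=h_i(\alpha_i)$ for all $i$. So by density there are $\alpha_i$ for $i<\tau$ such that no small $X\in N$ meets all the intervals $[\alpha_i,h(\alpha_i))$. These intervals are bounded in $\lambda$.
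\end{proof}

For the next lemma let $\delta=\delta_\iota$ with $\iota$ even, and let $\tau<\theta<\delta$ with $\tau$ regular in $\bar V$. Let $\langle m_i\mid i<\tau\rangle\in\bar V$ be an increasing sequence of markers above $\delta$. Let $m_i'$ be the next marker after $m_i$, and assume that $m_i'<m_{i+1}$. Put $\nu=\sup_im_i$ and $\lambda=\nu^+$. Put $\chi_0=\delta^+$, $\chi_{i+1}=m_i'$, and $\chi_i=(\sup_{l<i}m_l)^+$ for limit $i$. Fix a normal transitive $d:[\lambda]^2\to\tau$ in $\bar V$.

In $V$, let $S$ be the set of $\gamma<\lambda$ for which there are $\bar\nu<\bar\lambda$ in $(\theta,\delta)$ and an increasing cofinal map $e:\bar\lambda\to\gamma$ in $\bar V$ such that
\begin{itemize}
\item in $\bar V$, $\bar\lambda$ is regular and all fibers of the pullback of $d$ along $e$ have size less than $\bar\nu$, and
\item $\bar\lambda$ is $(\tau,\bar\nu)$-wild over $\bar V$.
\end{itemize}

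\begin{lemma}\label{reflection}
In $V$, let $\X=\prod_{i<\tau}(\OO_i\times\E_i)\times\X_\infty$, where
\begin{enumerate}
\item $\OO_i$ is canonically $\chi_i$-closed and $m_i$-cc,
\item $\E_i$ is canonically $m_i$-closed, $m_i'$-cc and of size at most $m_i'$, and
\item $\X_\infty$ is canonically $\lambda$-closed.
\end{enumerate}
Then $\X$ forces that $S$ is stationary.
\end{lemma}

\begin{proof}
Work in $\bar V$. Suppose that $p\in\D$ forces the hypotheses and that $(p,\dot u)$ forces that $\dot C$ is club in $\lambda$. All posets below are taken below the relevant parts of $(p,\dot u)$. By directly extending $p$, we may assume that $\dot\E_i$ and the coordinate of $\dot u$ in it are $\D_{<m_i'}$-names. Let $\T_i$ be the term poset for $\dot\E_i$ over $\D_{<m_i'}$, and let $\T_\infty$ be the term poset for $\dot\X_\infty$ over $\D$. Put
\[\T=(\D_{>\delta},\le^*)\times\prod_{i<\tau}\T_i\times\T_\infty.\]
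Let $T$ be $\T$-generic, with first coordinate $H$.

For $\chi\in\{\chi_i,m_i\}$ we have $\T=\T_{<\chi}\times\T_{\ge\chi}$, where $\T_{\ge\chi}$ is the $\chi$-directed closed product of $(\D_{\ge\chi},\le^*)$, $\T_\infty$ and the $\T_l$ for $l\ge i$. Moreover $|\T_{<m_i}|<m_i$, and $\T_{<m_i'}$ is $m_i'$-cc. So $\nu$ and $\lambda$ remain cardinals in $\bar V[T]$. By Fact \ref{laver} there is a normal measure $U_i$ on $m_i$ in $\bar V[T_{\ge m_i}]$, and it generates one in $\bar V[T]$. We choose these measures using a sequence of names in $\bar V$. Let $N_i=\bar V[T_{\ge\chi_i}]$.

Let $\OO_i^*$ be the set of $\D$-names for elements of $\dot\OO_i$, with $\dot a\le\dot b$ if this is forced by $(p_{<m_i},h)$ for some $h\in H_{>m_i}$. In $N_i$ this poset is canonically $\chi_i$-closed.

It is also $m_i$-cc in $\bar V[T]$. By Easton's lemma and the size of $\T_{<m_i}$, it is enough to see this in $\bar V[H_{>m_i}]$. An antichain of size $m_i$ there belongs to $\bar V$. By the Prikry property and closure, there is one $h\in H_{>m_i}$ such that for each pair from the antichain, some $r\le p_{<m_i}$ makes $(r,h)$ force that the pair is incompatible. By weak compactness one $r$ works for all pairs from a set of size $m_i$. This contradicts (1).

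\begin{claim}\label{N}
In $\bar V[T]$ there is a $\delta$-admissible forcing $\N$ which adds a generic for $\prod_i\OO_i^*$ and forces that $\lambda$ is $(\tau,\nu)$-wild over $\bar V[T]$.
\end{claim}

\begin{proof}
A condition is a triple $(s,\vec A,\vec q)$ as follows. The \emph{stem} $s$ is a finite partial function on $\tau$ with $s(i)<m_i$, and $A_i\in U_i$ for $i\notin\dom s$. Call $t$ \emph{possible} if it is a finite extension of $s$ whose new values $t(i)$ lie in $A_i$. For each $l<\tau$, $q_l\in N_l$ is a map from $\{t\restrict[l,\tau)\mid t\text{ possible}\}$ to $\OO_l^*$ which sends larger functions to stronger conditions. We write $q_l(t)$ for $q_l(t\restrict[l,\tau))$. An extension passes to a possible stem, shrinks the sets $A_i$ and strengthens the $q_l$ pointwise. It is direct if the stem is unchanged. Taking pointwise infima shows that $\le^*$ is $\delta^+$-directed closed. We write $r\cat t$ for the weakest extension of $r$ with stem $t$, and $r\cat\rho$ when a single value $\rho$ is added.

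We need two observations. First, the poset of parts $\langle A_l,q_l\mid l>i\rangle$ \emph{above $i$} belongs to $N_{i+1}$ and is $m_i'$-closed there. By Easton's lemma it adds no $m_i$-sequences over $\bar V[T]$.

Second, we can \emph{glue}. Suppose that $i\notin\dom s$, and that for almost all $\rho\in A_i$ we have $r^\rho\le^*r\cat\rho$ which agrees with $r$ above $i$. Then there is $r'\le^*r$ with $r'\cat\rho\le^*r^\rho$ for all $\rho\in A_i'$. To see this, shrink $A_i$ so that the measure one sets of $r^\rho$ below $i$ do not depend on $\rho$, and so that $\rho\mapsto q_l^\rho$ belongs to $N_l$ for each $l\le i$. This is possible since $\bar V[T]$ is an extension of $N_l$ by a forcing of size less than $m_i$. For $l\le i$ put $q'_l(t)=q_l^{t(i)}(t)$ if $i\in\dom t$, and $q'_l(t)=q_l(t)$ otherwise.

\emph{Admissibility.} Let $E$ be the set of conditions which decide a given statement. Alternatively, let $E$ be the set of conditions which bound a given name for an ordinal below a regular $\chi$, and work below a condition $r$ with $\chi\ne m_i$ for all $i\notin\dom s$. Call a condition good if it has a direct extension in $E$. By recursion on $i<\tau$, use the first observation to extend $r$ above $i$ so that the following holds. For each possible $t$ whose largest new index is $i$, if $r\cat t$ is good, then this is witnessed without changing the part above $i$.

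Now suppose that $i$ is above the new indices of $t$ and that $r\cat t\cat\rho$ is good for almost all $\rho\in A_i$. Then $r\cat t$ is good by gluing. Here we stabilize the decision, and we stabilize the bound if $\chi<m_i$ and take a supremum if $\chi>m_i$. So if $r$ were not good, we could shrink the $A_i$ so that no $r\cat t$ is good, contradicting the density of $E$. This gives the Prikry property. With the closure of $\le^*$, it also shows that cofinalities above $\delta$ stay above $\delta$.

\emph{The generic.} Consider the filter generated by the sequences $\langle q_l(s)\mid l<\tau\rangle$ from conditions in the generic. Fix a condition and $l<\tau$. Let $X_l$ be the set of $a\in\OO_l^*$ such that, for some finite $b\subseteq[l,\tau)\setminus\dom s$, $a$ is incompatible with $q_l(s\cup t)$ for almost all $t\in\prod_{i\in b}m_i$. These product measures are generated by rectangles.

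We claim that $X_l$ is not dense. Otherwise it contains a maximal antichain, which has size less than $m_l$. Choose a sequence $\langle\rho_i\rangle$ through all the witnessing rectangles. The values of $q_l$ on the finite pieces of $s\cup\vec\rho$ containing $s$ form a directed set of size at most $\tau$. A lower bound is incompatible with every member of the antichain, which is absurd.

So choose $a_l$ with no extension in $X_l$. Given a dense subset of $\prod_l\OO_l^*$, take a member $\vec a'\le\vec a$. Shrink the $A_i$ so that $a'_l$ is compatible with all values of $q_l$, and replace $q_l(t)$ by $q_l(t)\wedge a_l'$. This condition forces $\vec a'$ into the filter.

\emph{Wildness.} Fix a name for a strategy of I and a condition with stem $s$. We build a $\le^*$-decreasing sequence of length $\tau$, together with names for moves of II. At rounds in $\dom s$, II plays $0$. At any other round $i$, let $r$ be the current condition and let $\dot h_i$ name the move of I. For $\rho\in A_i$ and $\alpha<\lambda$, there are densely many parts above $i$ which belong to a direct extension of $r\cat\rho$ bounding $\dot h_i(\alpha)$.

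In a generic extension by the poset of parts above $i$, we can therefore choose by recursion an increasing sequence $\langle\alpha^i_\rho\mid\rho<m_i\rangle$ in $\lambda$, and conditions $r^\rho\le^*r\cat\rho$ which force $\dot h_i(\alpha_\rho^i)\le\alpha^i_{\rho+1}$ and whose parts above $i$ lie in the generic. By the first observation these sequences belong to $\bar V[T]$, and the parts above $i$ have a common extension. Pass to it and glue. Let II play $\alpha^i_\rho$, where $\rho$ is the generic value at $i$.

Take a lower bound at the end. If $X\in\bar V[T]$ has size less than $\nu$, then for large $i$ it misses $[\alpha_\rho^i,\alpha^i_{\rho+1})$ for almost all $\rho$. So by density the lower bound forces that II wins.
\end{proof}

Each element of $\T*\prod_i\dot\OO_i^*$ determines a condition $(p_{<\delta}\cup h,\dot v)\le(p,\dot u)$ in $\D*\dot\X$. For each $\alpha<\lambda$, densely many of these force $\dot C\cap(\alpha,\beta)\ne\emptyset$ for some $\beta<\lambda$. To see this, first strengthen $\dot v$ to a name for a condition deciding the next point of $\dot C$. Then directly extend $h$ to make the coordinates in $\dot\E_i$ into $\D_{<m_i'}$-names and to make that point a $\D_{<\nu}$-name. Finally bound it, using Lemma \ref{Dprikry} and $|\D_{<\delta}|\le\delta$.

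By Fact \ref{laver} take a highly supercompact $j:\bar V[T]\to M$ with critical point $\delta$ and $j(\ell_\delta)(\delta)=\N$. As $j(\T)$ is $j(\delta)$-closed, the model $\bar M=j(\bar V)$ contains all subsets of itself which lie in $M$ and have size less than $j(\delta)$. In particular $\bar M$ agrees with $\bar V[T]$ to a high rank, and it contains $j[T]$ and the restrictions of $j$ to the sets of names above. So $\delta$ is a stage of $j(\D)$, with factor $\N$.

Let $h^*$ be a $\le^*$-lower bound for $j[H]$. Force with $j(\D)$ over $\bar M$ below $p_{<\delta}\cup h^*$. Stage $\delta$ adds a $\bar V[T]$-generic $O$ for $\prod_i\OO_i^*$. The values of the names $j(\dot v)$, for $\dot v$ coming from $T*O$, form a directed subset of $j(\X)$ of size less than $j(\delta)$. A lower bound forces that $j(\dot C)$ is unbounded in $\gamma=\sup j[\lambda]<j(\lambda)$, and hence that $\gamma\in j(\dot C)$.

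Also $\gamma\in j(S)$, as witnessed by $\nu$, $\lambda$ and $j\restrict\lambda$. Indeed $\N$ makes $\lambda$ wild, the earlier stages form a forcing of size at most $\delta$, and the later stages add no subsets of $2^\lambda$. By elementarity, some extension of $(p,\dot u)$ forces that $\dot C$ meets $S$.
\end{proof}

\section{The failure of approachability in the final model}\label{final}

We start with the successors of singular cardinals.

\begin{lemma}\label{singular}
In $W$, if $\nu<\Omega$ is singular and $\theta$ is regular with $\cf(\nu)<\theta<\nu$, then $S^{\nu^+}_\theta\notin I[\nu^+]$.
\end{lemma}

\begin{proof}
By Corollary \ref{cardinals} there is $\xi$ such that $\nu=\mu_\xi$ or $\theta_\xi<\nu<\max w_\xi$, and $\nu$ is a limit of splitting points for $\xi$. It is singular in $\bar V$, and $\lambda=\nu^+$ is the same in $\bar V$ and $W$. Let $\tau=\cf^{\bar V}(\nu)$. By Corollary \ref{cardinals}(2), $\tau<\theta$. Let $\delta$ be the least $\delta_\iota$ above $\theta$. Then $\iota$ is even and $\delta<(\theta^+)^W$. Fix a normal transitive $d:[\lambda]^2\to\tau$ in $\bar V$, and define $S$ as in Section \ref{scheme}. By Corollary \ref{cardinals}(2), $S\subseteq S_\theta^\lambda$ in $W$.

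We first show that $S$ is stationary in the outer model for $\xi$, and hence in $W$. Fix a splitting point $m\in(\delta,\nu)$. In $\bar V$ choose pairs $m_i<m_i'$ of consecutive markers from $Z\setminus m$ which are cofinal in $\nu$, as in Section \ref{scheme}. We group the factors of $\U_{\ge m}$ by their floors. Let $\OO_i$ collect those with floor in $[\chi_i,m_i)$, let $\E_i$ collect those with floor in $[m_i,m_i')$, and let $\X_\infty$ collect those with floor at least $\lambda$. The floors of Cohen posets and of the $\G_\zeta^*$ are limits of markers or successors of such limits. So $\E_i$ is a product of fewer than $m_i'$ posets of the form $\Coll_\B(m_i,m_i')$. Thus Lemma \ref{reflection} applies to $\U_{\ge m}$. The rest of the forcing, $\U_{<m}*\dot\Sb$, is $\lambda$-cc.

Next we show that in $W$ no $\gamma\in S$ has a cofinal subset $B$ on which $d$ is constant. Suppose otherwise, and let $\bar\nu,\bar\lambda,e$ witness $\gamma\in S$. Choose cofinal sequences of length $\theta$ with $b_\epsilon<e(\alpha_\epsilon)<b_\epsilon'<b_{\epsilon'}$ for $\epsilon<\epsilon'$, where $b_\epsilon,b'_\epsilon\in B$. Thin them out so that $d(b_\epsilon,e(\alpha_\epsilon))$ and $d(e(\alpha_\epsilon),b'_\epsilon)$ are constant. By transitivity $d$ is bounded on $\{e(\alpha_\epsilon)\mid\epsilon<\theta\}$. So every proper initial segment of the cofinal set $\{\alpha_\epsilon\mid\epsilon<\theta\}\subseteq\bar\lambda$ is covered by a fiber, which is a set in $\bar V$ of size less than $\bar\nu$.

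Consider the outer model for the level $\xi'$ with $\theta_{\xi'}\le\theta<k_{\xi'}$. There is a splitting point $m$ for $\xi'$ with $\tau<m\le\theta$. This is clear unless $\theta$ is the successor of a singular limit of splitting points, and then we use that $\tau$ is regular in $\bar V$. The outer model is obtained by the $\tau^+$-closed forcing $\U_{\ge m}$, which keeps $\cf(\bar\lambda)\ge\theta$, followed by the $\theta$-cc forcing $\U_{<m}*\dot\Sb$. This contradicts Lemma \ref{uncovered}.

It remains to check $(*)$ of Lemma \ref{color} in $W$. If $\nu=\mu_\xi$, then $\nu$ is strong limit and we take $k=(2^\theta)^+$. Otherwise let $k$ be a splitting point for $\xi$ with $\max(\theta,\theta_\xi)<k<\nu$. Every $Y\in[\lambda]^{<k}$ is covered by a set $Y'\in V$ of size less than $k$. Since $d\in V$ and $k$ is inaccessible in $V$, there are fewer than $k$ functions $d(\cdot,\gamma)\restrict Y'$. So $(*)$ holds.
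\end{proof}

\begin{lemma}\label{regular}
In $W$, if $\theta<\Omega$ is regular and uncountable, then $S^{\theta^+}_\theta\notin I[\theta^+]$.
\end{lemma}

\begin{proof}
Let $\theta_\xi\le\theta<k_\xi$ and $k=(\theta^+)^W$. Then $k$ is a splitting point for $\xi$ and is measurable in $V$. So by Easton's lemma, the set of $\gamma<k$ which are weakly compact in $V$ is stationary in $W$. Those above $\theta$ have cofinality $\theta$ in $W$. There are two cases.

\emph{Case 1:} $\xi$ is a limit and $\theta<\max w_\xi$. For $\alpha<k$ let $t_\alpha$ be the Prikry sequence given by the generic for $\R_\xi(w_\xi)$. By density, for $\alpha\ne\alpha'$ the values $t_\alpha(\zeta)$ and $t_{\alpha'}(\zeta)$ are defined and distinct for all large $\zeta<\xi$. A \emph{trace} of $\alpha$ is a restriction of $t_\alpha$ to a cofinal subset of $\xi$.

\emph{Case 2:} otherwise. The \emph{trace} of $\alpha$ is the $\alpha$th Cohen function $\sigma_\xi\to2$ added by $\C_\xi$.

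In either case no function is a trace of two different ordinals. A \emph{key} is an array $P=\langle(i_{\epsilon,v},\beta_{\epsilon,v})\mid\epsilon\in J,\ v<n_\epsilon\rangle$ of pairs of ordinals. For a set $a$ of ordinals, let $P(a)$ be the function on $J$ whose value at $\epsilon$ is the least $v$ such that $a$ has an $i_{\epsilon,v}$th element and it is below $\beta_{\epsilon,v}$. If there is no such $v$, the value is $n_\epsilon$.

\begin{claim}\label{decode}
Let $\gamma<k$ be sufficiently large and weakly compact in $V$, and let $A\in W$ be cofinal in $\gamma$ of order type $\theta$. Then there is a key $P\in V_\gamma$ such that $P(A)$ is a trace of $\gamma$.
\end{claim}

The lemma follows from the claim. Given $\vec a$, there is a club of $\gamma<k$ with the following property: whenever $\beta<\gamma$, $P\in V_\gamma$ and $P(a_\beta)$ is a trace of $\alpha$, then $\alpha<\gamma$. Let $\gamma$ be as in the claim and in this club, and suppose that $A$ witnesses that it is approachable. The key $P$ from the claim satisfies $P(A)=P(A\cap\beta')$ for all large $\beta'<\gamma$. So $P(a_\beta)$ is a trace of $\gamma$ for some $\beta<\gamma$, a contradiction.

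We prove the claim by a density argument. Let $\dot A$ be a name for the increasing enumeration of such a set in $W$.

\emph{Proof in Case 1.} By Corollary \ref{bounded} we may fix the part of our condition outside $\K_\xi$ and treat $\dot A$ as a $\K_\xi$-name. Lemma \ref{prikry} applies to $\K_\xi$ with $\chi=\mu_\xi^+\le\theta$. Let $\tau=\cf^V(\xi)<\mu_\xi$. We may assume that the last used level $\eta<\xi$ has $\kappa_\eta>\tau$, and that $\gamma$ is in the domain of all objects at levels in $(\eta,\xi)$.

Let $l$ be any direct extension of this condition and let $\zeta\in(\eta,\xi)$. We will find $l^*\le_\zeta l$ and pairs $(i_v,\beta_v)\in\theta\times\gamma$ for $v<\kappa_\zeta$ such that $l^*$ forces
\[t_\gamma(\zeta)\text{ is the least $v$ with }\dot A(i_v)<\beta_v.\]
Doing this successively for $\tau$ levels cofinal in $\xi$ and taking a lower bound gives the key.

The \emph{free part} of a $\le_\zeta$-extension of $l$ consists of the coordinates at least $\gamma$ of the $q_{\zeta'}$ for $\zeta<\zeta'\le\xi$. The rest is its \emph{fixed part}. Among any $\gamma$ such extensions, two have compatible fixed parts. This is because compatibility can be tested on the tuples $(f,[c],[g],q\restrict\gamma)$ at levels in $(\zeta,\xi)$ and on $(c_\xi,q_\xi\restrict\gamma)$, which range over a product of at most $\mu_\xi$ many $\gamma$-cc posets.

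Let $r\le_\zeta l$. For each $\beta<\gamma$, two applications of Lemma \ref{prikry} give $r_\beta\le_\zeta r$, $i<\theta$ and $\beta'<\gamma$ with $r_\beta\Vdash\beta<\dot A(i)<\beta'$. Choose $\gamma$ of these with the same $i$ and disjoint intervals, and then two with compatible fixed parts. We obtain $r^0,r^1\le_\zeta r$ and a pair $(i,\beta)$ such that $r^0\Vdash\dot A(i)<\beta$ and $r^1\Vdash\dot A(i)\ge\beta$. We may assume that the fixed part of $r^1$ extends that of $r^0$.

Now build a $\le_\zeta$-decreasing sequence $\langle r_v\mid v\le\kappa_\zeta\rangle$ with $r_0=l$. At step $v$, apply the last paragraph to $r_v$ to get $(i_v,\beta_v)$, $l_v=r_v^0$ and $r_{v+1}=r_v^1$. Then $l_v$ forces that $v$ is least with $\dot A(i_v)<\beta_v$. Let $l^*$ have the fixed part of $r_{\kappa_\zeta}$. At each level $\zeta'\in(\zeta,\xi]$, let its free part be the mixture of the free parts of the $l_v$ over that of $l$, using the truth values $b_v\in\B_\gamma$ of ``$\dot t_\gamma(\zeta)=v$''. This is legitimate since $\kappa_\zeta<\theta$, and $l^*\le_\zeta l$.

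Let $x\in A_\zeta$ and $v=x(\gamma)$. For each $\zeta'\in(\zeta,\xi]$, the condition $\pi((l^*\cat x)\restrict\zeta')$ lies below $b_v$. Hence $l^*\cat x\preceq l_v$. By $(\ddagger)$, $l^*\cat x$ forces the displayed statement. These conditions are predense below $l^*$, so $l^*$ forces it too.

\emph{Proof in Case 2.} We treat $\dot A$ as a $\K_{\xi+1}$-name and use the outer model for $\xi$. There is a splitting point $m$ with $\sigma_\xi<m\le\theta$. We can take $m=\theta_\xi$ if $\xi$ is not a limit, and $m=\theta$ otherwise. Let $\Z$ consist of the coordinates at least $\gamma$ of the collapse at level $\xi$ with floor $\theta$. Let $Y$ be generic for the rest of $\U_{\ge m}$.

In $V[Y]$, $\Z$ is $m$-closed, $\U_{<m}*\dot\Sb$ is $m$-cc, and $\theta$ is regular. If $\gamma$ is large enough, then after removing $\Z$ there are fewer than $\gamma$ factors with floor below $k$, and all of them are $\gamma$-cc. So $\gamma$ is also regular in $V[Y]$.

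Work in $V[Y]$ and let $q\in\Z$. By Fact \ref{standard}(3), for each $\beta<\gamma$ there are $i<\theta$, $\beta'<\gamma$ and an extension of $q$ which forces $\beta<\dot A(i)<\beta'$, with no further help from $\U_{<m}*\dot\Sb$. Two of these have the same $i$ and disjoint intervals. So there are $q^0,q^1\le q$ and a pair $(i,\beta)$ such that $q^0$ forces $\dot A(i)<\beta$ and $q^1$ forces $\dot A(i)\ge\beta$.

Given $\epsilon<\sigma_\xi$, let $q^*\le q$ be the mixture of $q^0$ and $q^1$ according to bit $\epsilon$ of the $\gamma$th Cohen function. If a condition $l$ in the factor of $\K_{\xi+1}$ complementary to $\Z$ decides this bit to be $v$, then $(l,q^*)\preceq(l,q^v)$. So by $(\ddagger)$, $q^*$ forces that the bit is $0$ exactly when $\dot A(i)<\beta$. Do this successively for all $\epsilon<\sigma_\xi$ and take a lower bound. The pairs obtained form a key with $n_\epsilon=1$. It belongs to $V_\gamma$, since $Y$ adds no sequences of length $\sigma_\xi$. This proves the claim and the lemma.
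\end{proof}

By Corollary \ref{cardinals}, the sets of rank less than $\Omega$ in $W$ form a model of ZFC in which $\aleph_{\omega^2}$ is strong limit. By Lemmas \ref{singular} and \ref{regular} it satisfies (1) and (2) of Theorem \ref{main}. This completes the proof.

\end{document}
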